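\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\fw}{\mathfrak{w}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
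\newtheorem*{summary}{Summary of the contents}

\title[Maps to low degree hypersurfaces]{Maps from arbitrary projective schemes to low degree hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterise the collections of projective schemes for which the spaces of maps to smooth hypersurfaces, base points allowed, are irreducible of the expected dimension once the number of variables is large in terms of the degree of the hypersurface alone. This happens for every degree precisely when the dimension is the expected one for a single quadric. No smoothness or positivity is required of the source.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

Rational curves on a smooth hypersurface of low degree form irreducible families of the expected dimension, and the number of variables needed for this does not grow with the degree of the curves. For sources of higher dimension, the results in the literature ask for more and more variables as the degree of the map increases. In this paper we determine when such growth is really needed. The source can be any projective scheme, and the answer depends on one invariant, which measures how quickly products of two linear forms are lost when some linear forms are discarded.

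Throughout, $d\geq 2$ is an integer and $K$ is an algebraically closed field of characteristic $0$ or $p>d$. Let $X\subset\PP^{n-1}$ be a smooth hypersurface over $K$, defined by a form $f$ of degree $d$. The circle method was used to study maps $\PP^1\to X$ by Browning and Vishe \cite{BV}, and maps from curves of higher genus by Hase-Liu \cite{HL1}. Our starting point is the theorem of Browning and Yamagishi \cite{BY} that $\Mor_e(\PP^2,X)$ is irreducible of the expected dimension when $n>2^d(d-1)(de+1)$. Mishra \cite{Mi} has extended this to $\Mor_e(\PP^r,X)$, in the range
\begin{equation}\label{eq:mishra}
n>2^d(d-1)\binom{de+r-1}{r-1}.
\end{equation}
Sharper bounds for $e=1$ in characteristic $0$ are due to Beheshti and Riedl \cite{BR}. Mishra also announces forthcoming work of Hase-Liu on general projective sources, based on \cite{HL2}. We have not seen that work and cannot compare its hypotheses with ours.

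Let $Y$ be a non-empty closed subscheme of a projective space, with homogeneous coordinate ring $A=\bigoplus_j A_j$ and Hilbert function $h(j)=\dim A_j$. We write
$$
Q_e(Y,X)=\{[\g]\in\PP(A_e^n): f(\g)=0 \text{ in } A_{de}\},
$$
and we let $\Mor_e(Y,X)$ be the open subscheme on which $g_1,\dots,g_n$ have no common zero in $Y$. If $Y$ is integral and $A_e=H^0(Y,\cO(e))$, then the latter parameterises all morphisms $Y\to X$ that pull $\cO(1)$ back to $\cO(e)$. The \emph{expected dimension} of both spaces is $nh(e)-h(de)-1$. We omit the subscript when $e=1$, a case to which one can always reduce by a Veronese embedding, and we put
$$
\mu=nh(1)-h(d)-1.
$$
The empty set is given dimension $-1$.

For a linear subspace $W\subset A_1$, let $W^j\subset A_j$ be the span of the products of $j$ elements of $W$. We define $\lambda_j(Y)$ to be the least positive integer such that
\begin{equation}\label{eq:lambda}
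\dim (A_j/W^j)\leq \lambda_j(Y)\dim(A_1/W)\quad\text{for every } W\subset A_1.
\end{equation}
Thus $\lambda_1(Y)=1$. Our basic invariant is $\lambda(Y)=\lambda_2(Y)$.

\begin{remark}\label{r:nec}
On tuples with entries in $W$, the equation $f(\g)=0$ imposes at most $\dim W^d$ conditions. Hence
$$
\dim Q(Y,X)\geq \mu+\dim(A_d/W^d)-n\dim(A_1/W).
$$
In particular, if $n<\lambda_d(Y)$ then $\dim Q(Y,X)>\mu$ for \emph{every} hypersurface $X$ of degree $d$.
\end{remark}

Our main result shows that once this obstruction is under control for quadrics, there is no further obstruction in any degree. For a positive integer $\lambda$, put
$$
n_0(d,\lambda)=\binom{d(d+1)\lambda^{d-1}+d-1}{d-1}.
$$

\begin{theorem}\label{t:main}
Let $Y$ be a projective scheme with $\lambda(Y)\leq\lambda$, and let $X\subset\PP^{n-1}$ be a smooth hypersurface of degree $d$ with $n\geq n_0(d,\lambda)$. Then $Q(Y,X)$ is an integral complete intersection of dimension $\mu$, in which $\Mor(Y,X)$ is dense. If $X$ is the Fermat hypersurface, or is general with respect to $Y$, then $n>d(d+1)\lambda^{d-1}$ suffices.
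\end{theorem}

\begin{corollary}\label{c:equiv}
For any collection $\mathcal{Y}$ of closed subschemes of projective spaces over $K$, the following are equivalent.
\begin{enumerate}
\item[(i)] The numbers $\lambda(Y)$, for $Y\in\mathcal{Y}$, are bounded.
\item[(ii)] There is a quadric $X$ such that $Q(Y,X)$ has the expected dimension for all $Y\in\mathcal{Y}$.
\item[(iii)] For each $d\geq 2$, less than the characteristic if this is positive, there exists $n_d$ such that $Q_e(Y,X)$ is integral of the expected dimension for all $Y\in\mathcal{Y}$, all $e\geq1$, and all smooth hypersurfaces $X\subset\PP^{n-1}$ of degree $d$ with $n\geq n_d$.
\end{enumerate}
\end{corollary}

The criterion can be checked for many unbounded collections. These include rational surfaces with arbitrarily many exceptional lines, and varieties carrying a primitive polarisation.

\begin{corollary}\label{c:ex}
Let $Y$ be embedded by the complete linear system of a very ample line bundle $L$, where $(Y,L,\lambda)$ is one of the following.
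\begin{enumerate}
\item[(i)] $Y=\PP^r$ and $L=\cO(e)$ for any $e\geq1$, with $\lambda=2^{r+1}$.
\item[(ii)] $Y$ is the blow-up of $\PP^2$ at any finite set of distinct points that is cut out, as a scheme, by curves of degree $t$, and $L=eH-E$ for any $e\geq 3t$, with $\lambda=24$. Here $H$ is the class of a line and $E$ is the exceptional divisor.
\item[(iii)] $Y$ is a complex abelian variety or flag variety of dimension $r$ and $L$ is arbitrary, with $\lambda=2^{r+1}$.
\item[(iv)] $Y$ is a complex K3 surface with Picard group $\ZZ L$, or a complex Gieseker--Petri general curve of genus at least $4$ and $L=\omega_Y$, with $\lambda=8$.
\end{enumerate}
Let $X\subset\PP^{n-1}$ be a smooth hypersurface of degree $d$ with $n\geq n_0(d,\lambda)$. Then $\Mor(Y,X)$ is integral of dimension $\mu$, and its general member is a closed embedding.
\end{corollary}

Case (i) removes the dependence on $e$ from \cite{BY} and \cite{Mi}, although \eqref{eq:mishra} is the better bound for small $e$. For other rational surfaces the dependence cannot be removed. Proposition \ref{p:fail} exhibits conic bundles with $h(d)\leq d^2h(1)$ for which $\Mor(Y,X)$ itself is too large until $n$ is comparable with the degree of $Y$.

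The exponent $d-1$ in the last sentence of Theorem \ref{t:main} is optimal. Indeed, a linear space $Y=\PP^{\lambda-1}$ has $\lambda(Y)=\lambda$ and $\lambda_d(Y)=\binom{\lambda+d-2}{d-1}$. In characteristic $0$ we can approach the bound of Remark \ref{r:nec} for each individual source.

\begin{theorem}\label{t:sharp}
Suppose that $K$ has characteristic $0$, and put $\Lambda=\lambda_1(Y)+\dots+\lambda_d(Y)$. Then $Q(Y,X)$ is an integral complete intersection of dimension $\mu$, in which $\Mor(Y,X)$ is dense, in each of the following cases:
\begin{enumerate}
\item[(i)] $X$ is the Fermat hypersurface or is general, and $n>2\Lambda$;
\item[(ii)] $X$ is smooth and $n\geq\binom{2\Lambda+d-1}{d-1}$;
\item[(iii)] $X$ is a smooth cubic and $n>12\Lambda$.
\end{enumerate}
\end{theorem}

Thus, for every $Y$, the number of variables needed to handle general hypersurfaces of all degrees up to $d$ lies between $\max_{j\leq d}\lambda_j(Y)$ and $2d+1$ times this quantity. For arbitrary smooth hypersurfaces our bound is linear in $\Lambda$ when $d\leq3$, but only polynomial when $d\geq4$; see Remark \ref{r:final}.

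\medskip

We now sketch the argument. The desired conclusion is an open condition on $f$, and it passes from a linear section of $X$ to $X$. By a theorem of Starr \cite{St} on linear sections, it is therefore enough to treat the Fermat form. Over a finite field, the number of solutions is then
$$
q^{-h(d)}\sum_{\alpha\in A_d^*}\Big(\sum_{a\in A_1}\psi(\alpha(a^d))\Big)^n,
$$
for an additive character $\psi$. Following Pugin \cite{Pu} and Sawin \cite{Sa}, we estimate the inner sum by Katz's theorem, in terms of the codimension $k$ of the singular locus of $a\mapsto\alpha(a^d)$. We then group the functionals $\alpha$ according to $k$. This grouping was used for $\PP^1$ by Hase-Liu \cite{HL3}, who records that Sawin found it independently.

On a curve, the functionals are understood through Dirichlet approximation, which attaches a divisor to each $\alpha$. We have no such description on a general scheme, and we make no division into major and minor arcs. The new ingredient is a direct proof that the functionals with a given $k$ form a variety of dimension $O_{d,\lambda}(k)$. We expand about a smooth point $a$ of the singular locus and filter $A_d$ by the powers of $a$. On each graded piece, the singular locus is seen only through its tangent space $W$. This is a linear space of codimension $k$, and so \eqref{eq:lambda} applies. Differentiation along a singular locus is familiar from work on the Schmidt rank, such as \cite{AKZ, CM, KLP}, and the passage from twofold to $d$-fold products is in the spirit of Pl\"unnecke's inequality.

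\begin{summary}
Section \ref{s:prem} establishes the basic properties of $\lambda$ and bounds it in our examples. In Section \ref{s:red} we reduce to the Fermat hypersurface, deduce the corollaries and construct the conic bundles mentioned above. Section \ref{s:sing} contains the dimension estimates, which are the core of the paper, together with the circle method. These are combined in Section \ref{s:proof}.
\end{summary}

\section{Preliminary facts about graded algebras}\label{s:prem}

\subsection*{Notation}
By an \emph{algebra} we mean a commutative graded $K$-algebra $A$, with $A_0=K$, that is generated by a non-zero finite dimensional space $V=A_1$. We put $m=\dim V$, and we define $h(j)$, $\lambda_j(A)$ and $\lambda(A)=\lambda_2(A)$ as before. Products of subspaces always denote linear spans. By polarisation, $W^j$ is spanned by the $j$th powers of elements of $W$ when $j\leq d$. If $A'$ is a quotient of $A$, then
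\begin{equation}\label{eq:quot}
\lambda_j(A')\leq\lambda_j(A),
\end{equation}
since the preimage in $A_1$ of a subspace of $A_1'$ has the same codimension.

\subsection*{Generators}
A subspace of small codimension contains a few elements that generate almost all of $A$.

\begin{lemma}\label{l:gen}
Suppose that $\lambda(A)\leq\lambda$, and let $W\subset V$ have codimension $k$. Then there exist $w_1,\dots,w_\lambda\in W$ whose span $\fw$ satisfies
$$
\dim(A_{i+1}/\fw^iV)\leq i\lambda^ik\quad\text{for all } i\geq0.
$$
In particular, there exist $v_1,\dots,v_\lambda\in V$ with $A_2=v_1V+\dots+v_\lambda V$.
\end{lemma}

\begin{proof}
Each $\beta\in A_2^*$ defines a bilinear form $(a,b)\mapsto\beta(ab)$ on $V$. Suppose that this form has rank $\varrho$ and kernel $W'$. A tangent vector at $\beta$ to the locus of forms of rank $\varrho$ vanishes on $W'\times W'$, and so lies in $(A_2/W'^2)^*$. Hence this locus has dimension at most $\lambda\varrho$. It follows that
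$$
\{(w_1,\dots,w_\lambda,\beta)\in W^{\oplus\lambda}\times A_2^*:\beta(w_lV)=0\text{ for all } l\}
$$
has dimension at most $\max_\varrho(\lambda\varrho+\lambda(m-\varrho))=\lambda m$. Since $W^{\oplus\lambda}$ has dimension $\lambda(m-k)$, some fibre of the projection to it has dimension at most $\lambda k$. For the corresponding tuple we have $\dim(A_2/\fw V)\leq\lambda k$.

The case $W=V$ provides $v_1,\dots,v_\lambda$, and then $A_{i+1}=\sum_l v_lA_i$ for all $i\geq1$. The same identity holds in $A/\fw A$, whence $\dim(A_{i+1}/\fw A_i)\leq\lambda^ik$ for $i\geq1$. Put $c_i=\dim(A_{i+1}/\fw^iV)$. The inclusions $\fw(\fw^{i-1}V)\subset\fw A_i\subset A_{i+1}$ give $c_i\leq\lambda c_{i-1}+\lambda^ik$. As $c_0=0$, the lemma follows by induction.
\end{proof}

\subsection*{Segre and Veronese embeddings}

\begin{lemma}\label{l:segre}
Let $S=K[u_0,\dots,u_r]$, let $e\geq0$ and put $C=\bigoplus_jA_j\otimes S_{je}$. Then $\lambda(C)\leq2^{r+1}\lambda(A)$.
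\end{lemma}

\begin{proof}
Let $W\subset V\otimes S_e$ have codimension $k$. The torus that rescales the variables $u_i$ acts on $C$, and the closure of the orbit of $W$ in the Grassmannian contains a fixed point. The dimension of $W^2$ can only drop in the limit. We may therefore assume that $W=\bigoplus_{|\ba|=e}W_\ba\otimes u^\ba$, where $W_\ba\subset V$ has codimension $k_\ba$ and $\sum k_\ba=k$.

Let $|\bb|=2e$. For each decomposition $\bb=\ba+\ba'$ with $|\ba|=e$, the $u^\bb$-component of $W^2$ contains $(W_\ba\cap W_{\ba'})^2$. Its codimension in $A_2$ is thus at most $\lambda(A)(k_\ba+k_{\ba'})$. We average over the decompositions with the weights
$$
\pi(\ba,\bb)=\binom{2e}{e}^{-1}\prod_{i=0}^r\binom{b_i}{a_i},
$$
which sum to $1$ over $\ba$ and are unchanged when $\ba$ is replaced by $\ba'$. This yields
$$
\dim(C_2/W^2)\leq2\lambda(A)\sum_\ba k_\ba\sum_\bb\pi(\ba,\bb).
$$
The sum of $\prod_i\binom{b_i}{a_i}$ over $\bb$ is the coefficient of $x^e$ in $\prod_i(1-x)^{-a_i-1}$, which is $\binom{2e+r}{e}$. Hence
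$$
\sum_\bb\pi(\ba,\bb)=\prod_{i=1}^r\frac{2e+i}{e+i}\leq2^r,
$$
and the lemma follows.
\end{proof}

\begin{lemma}\label{l:ver}
If $\lambda(A)\leq\lambda$ and $e\geq1$, then $A^{(e)}=\bigoplus_jA_{je}$ satisfies $\lambda(A^{(e)})\leq2^\lambda\lambda$.
\end{lemma}

\begin{proof}
Take $v_1,\dots,v_\lambda$ as in Lemma \ref{l:gen}, and let $S$ be a polynomial ring in $\lambda$ variables. The rule $a\otimes P\mapsto aP(v_1,\dots,v_\lambda)$ defines a homomorphism $\bigoplus_jA_j\otimes S_{j(e-1)}\to A^{(e)}$. It is surjective in degree $1$, and hence in all degrees. Now apply \eqref{eq:quot} and Lemma \ref{l:segre}.
\end{proof}

\subsection*{Semistable sources}
The \emph{second Hilbert point} of $A$ is the quotient $\Sym^2V\to A_2$, viewed as a point of a Grassmannian on which $\mathrm{SL}(V)$ acts.

\begin{lemma}\label{l:git}
If the second Hilbert point is semistable, then $\dim(A_2/W^2)\leq 2h(2)k/m$ for every $W\subset V$ of codimension $k$.
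\end{lemma}

\begin{proof}
Extend a basis of $W$ to a basis of $V$. Give weight $-k$ to the basis vectors in $W$ and weight $m-k$ to the others, so that the weights sum to $0$. By the Hilbert--Mumford criterion, $A_2$ has a basis of monomials whose total weight is at most $0$. Every monomial has weight at least $-2k$. At least $\dim(A_2/W^2)$ members of this basis lie outside $W^2$, and these have weight at least $m-2k$. Hence $m\dim(A_2/W^2)\leq2kh(2)$.
\end{proof}

\subsection*{Blow-ups of the plane}

\begin{lemma}\label{l:blow}
Let $(Y,L)$ be as in Corollary \ref{c:ex}(ii), with $\nu\geq 1$ points blown up. Then $\lambda(Y)\leq24$ and $h(j)=\binom{je+2}{2}-\nu\binom{j+1}{2}$.
\end{lemma}

\begin{proof}
The divisor $G=tH-E$ is base point free on the surface $Y$, and so has three sections $b_0,b_1,b_2$ with no common zero. For $D=uH-jE$ we get an exact Koszul complex
$$
0\to\cO(D-3G)\to\cO(D-2G)^{3}\to\cO(D-G)^{3}\to\cO(D)\to0.
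$$
We have $H^1(aH)=0$ for all $a$. Serre duality gives $H^1(aH+E)=0$ for all $a$, and $H^2(aH+bE)=0$ for all $b$ when $a\geq-2$.

The complex shows that $H^1(D)=0$ if $H^1(D-G)=H^2(D-2G)=0$. By induction on $j\geq0$, we obtain $H^1(D)=0$ for $u\geq(j+1)t$. The complex also shows that $H^0(D)=\sum_ib_iH^0(D-G)$ if $H^1(D-2G)=H^2(D-3G)=0$. These vanishings hold when $j\geq1$ and $u\geq(j+2)t$.

Since $je\geq(j+2)t$ for $j\geq1$, iteration gives
$$
H^0(jL)=\langle b_0,b_1,b_2\rangle^j\,H^0(\PP^2,\cO(j(e-t))).
$$
Thus the section ring of $L$ is generated in degree $1$. It is a quotient of the algebra in Lemma \ref{l:segre} formed from a polynomial ring in three variables, with $r=2$ and with $e-t$ in place of $e$. This polynomial ring has $\lambda=3$, so $\lambda(Y)\leq24$. Finally, $h(j)=\chi(jL)$ is given by the Riemann--Roch theorem.
\end{proof}

\section{Reduction to the Fermat hypersurface}\label{s:red}

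Fix an algebra $A$. A form $f$ of degree $d$ in $n$ variables defines a polynomial map $V^{\oplus n}\to A_d$. We write $M(A,f)$ for its scheme-theoretic fibre over $0$. This is a cone cut out by $h(d)$ forms, and so each of its components has dimension at least $nm-h(d)$. We say that $f$ is \emph{good} if $M(A,f)$ is integral of dimension $nm-h(d)$.

Suppose that $A$ is the coordinate ring of $Y$ and that $f$ is good. At a smooth point $\g$ of $M(A,f)$ the differential of our map is onto, which means that
\begin{equation}\label{eq:smooth}
\sum_{i=1}^n\frac{\partial f}{\partial x_i}(\g)\,V=A_d.
\end{equation}
Then $g_1,\dots,g_n$ have no common zero in $Y$. Hence $Q(Y,X)$ is an integral complete intersection of dimension $\mu$, and $\Mor(Y,X)$ is non-empty, therefore dense. So it is enough to show that the forms in Theorems \ref{t:main} and \ref{t:sharp} are good.

\begin{lemma}\label{l:open}
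The good forms in a given number of variables make up a Zariski open set. If $\iota:K^s\to K^n$ is an injective linear map and $f\circ\iota$ is good, then $f$ is good.
\end{lemma}

\begin{proof}
For the first claim we may assume that a good form exists. Then $nm-h(d)\geq1$, because forms of degree $d$ cannot cut out the reduced origin. The forms with $\dim M(A,f)=nm-h(d)$ make up an open set, by semicontinuity of fibre dimension at the vertex. Over this set, the projectivised cones form a proper flat family of complete intersections, and the locus of geometrically integral fibres is open \cite[Thm.~12.2.4]{EGA}. A Cohen--Macaulay cone of positive dimension is integral exactly when its projectivisation is. This proves the first claim.

The scheme $M(A,f\circ\iota)$ is cut out of $M(A,f)$ by $(n-s)m$ linear forms. Its dimension shows that the equations of $M(A,f)$, followed by these linear forms, are a regular sequence. It now suffices to know that a graded ring $R$ is a domain if $R/(l)$ is a domain for some non-zero-divisor $l$ of degree $1$. This holds because each non-zero element of $R$ is a power of $l$ times an element outside the prime ideal $(l)$.
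\end{proof}

The next result is essentially due to Starr \cite{St}, who works over $\CC$. We include a proof that is valid over $K$.

\begin{lemma}\label{l:starr}
Let $f$ be a non-singular form of degree $d$ in $n\geq\binom{s+d-2}{d-1}$ variables. Then the map $\iota\mapsto f\circ\iota$ from $\Hom(K^s,K^n)$ to $K[z_1,\dots,z_s]_d$ is dominant.
\end{lemma}

\begin{proof}
Let $B=K[z_1,\dots,z_s]_{d-1}$, so that $\dim B\leq n$. The differential at $\iota$ is onto if the forms $(\partial f/\partial x_i)\circ\iota$ span $B$. Suppose that this never happens. Then the cones
$$
Z_\beta=\{\iota:\beta((\partial f/\partial x_i)\circ\iota)=0\text{ for all } i\},\qquad[\beta]\in\PP(B^*),
$$
cover $\Hom(K^s,K^n)$. Hence one of them has codimension at most $\dim B-1<n$. The set of $[\beta]$ with $\codim Z_\beta<n$ is closed and is invariant under $\mathrm{GL}_s$.

Powers of linear forms span $B$, and so this set has a member with $\beta(z_1^{d-1})\neq0$. Rescale $z_2,\dots,z_s$ by a parameter tending to $0$. In the limit we find that the set contains the functional $P\mapsto P(1,0,\dots,0)$. But $\nabla f$ vanishes only at the origin, so for this functional $Z_\beta=\{\iota:\iota(1,0,\dots,0)=0\}$. This has codimension $n$, a contradiction.
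\end{proof}

We shall prove the following result in Section \ref{s:proof}.

\begin{theorem}\label{t:fermat}
Let $A$ be an algebra. Put $\Lambda=\frac12d(d+1)\lambda^{d-1}$ for an integer $\lambda\geq\lambda(A)$, or else assume that $K$ has characteristic $0$ and put $\Lambda=\lambda_1(A)+\dots+\lambda_d(A)$. Then $x_1^d+\dots+x_n^d$ is good for $n>2\Lambda$. In the second case, if $d=3$ and $n>12\Lambda$, then every non-singular cubic form in $n$ variables is good.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:sharp}]
The statements about Fermat and cubic hypersurfaces are contained in Theorem \ref{t:fermat}. Those about general hypersurfaces then follow from Lemma \ref{l:open}. In particular, the good forms in $s=2\Lambda+1$ variables make up a dense open set. If $f$ is non-singular and $n\geq\binom{2\Lambda+d-1}{d-1}$, then Lemma \ref{l:starr} shows that $f\circ\iota$ is good for general $\iota$. Since $n\geq s$, such an $\iota$ is injective. Hence $f$ is good, by Lemma \ref{l:open}.
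\end{proof}

\begin{proof}[Proof of Corollary \ref{c:equiv}]
Lemma \ref{l:ver} and Theorem \ref{t:main} show that (i) implies (iii). Clearly (iii) implies (ii), and (ii) implies (i) by Remark \ref{r:nec}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ex}]
We first check that $\lambda(Y)\leq\lambda$. In case (i) this is Lemma \ref{l:segre}, with $A$ a polynomial ring in one variable. In case (ii) it is Lemma \ref{l:blow}. For the other cases we use Lemma \ref{l:git}.

In case (iii), the theta group or the semisimple group acts irreducibly on $V$ and preserves $Y$. Kempf \cite{Ke} has shown that the stabiliser of an unstable point lies in a proper parabolic subgroup, so the second Hilbert point is semistable. Moreover $h(2)\leq2^rm$, by the Riemann--Roch theorem or Weyl's dimension formula. In case (iv), the second Hilbert point is semistable by Farkas and Rim\'anyi \cite[Sect.~11]{FR} for the surfaces, and by Fedorchuk and Jensen \cite{FJ} for the curves. In genus $g$, the pair $(m,h(2))$ is $(g+1,4g-2)$ or $(g,3g-3)$, respectively.

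Thus Theorem \ref{t:main} applies to $Y$. Write $r=\dim Y$. In each case $\lambda\geq2r+2$, so the theorem also applies to the linear space $\PP^{2r+1}$, and $X$ contains such a space. A general linear map embeds the smooth variety $Y$ in it. The closed embeddings therefore form a non-empty open subset of $\Mor(Y,X)$.
\end{proof}

We end this section by showing that a bound for $\lambda(Y)$ cannot be replaced by a bound for $h(d)/h(1)$. This is so even for smooth rational surfaces, and even if maps with base points are discarded.

\begin{proposition}\label{p:fail}
For each $e\geq1$ there is a smooth rational surface $Y\subset\PP^{2e+2}$ of degree $4e$, with $h(d)\leq d^2h(1)$, such that
$$
\dim\Mor(Y,X)\geq\mu+d(d-1)e+d-n
$$
for every hypersurface $X\subset\PP^{n-1}$ of degree $d$ that contains a plane.
\end{proposition}

\begin{proof}
Let $B$ be the coordinate ring of $Y_0=\PP^1\times\PP^1$, embedded by $\cO(1,e)$, so that $\dim B_j=(j+1)(je+1)$. Choose $b\in B_2$ defining a smooth curve, and put $A=B[z]/(z^2-b)$. Then $Y=\operatorname{Proj}A$ is a smooth double cover of $Y_0$. It is a conic bundle over the second factor, and so it is rational. We have $h(1)=2e+3$ and $h(d)=2d^2e+2d+1$.

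Since $X$ contains a plane, $\Mor(Y_0,X)$ is non-empty. It embeds in $\Mor(Y,X)$, and its dimension is at least
\[
n\dim B_1-\dim B_d-1=\mu+\dim B_{d-1}-n.\qedhere
\]
\end{proof}

\section{Singular loci and exponential sums}\label{s:sing}

For $\alpha\in A_d^*$ we define
$$
\Sing(\alpha)=\{a\in V:\alpha(a^{d-1}V)=0\},\qquad\rk(\alpha)=m-\dim\Sing(\alpha).
$$
Thus $\Sing(\alpha)$ is the cone on which the gradient of $a\mapsto\alpha(a^d)$ vanishes, and $\rk(\alpha)=0$ only when $\alpha=0$. The sets
$$
U_k=\{\alpha\in A_d^*:\rk(\alpha)\leq k\}
$$
are closed cones, and our aim is to bound their dimensions linearly in $k$. All loci in this section carry their reduced structure.

\subsection{Characteristic zero}

\begin{proposition}\label{p:zero}
If $K$ has characteristic $0$, then $\dim U_k\leq(\lambda_1(A)+\dots+\lambda_d(A))k$.
\end{proposition}

\begin{proof}
Let $Z$ be an irreducible component of $U_k$. The set of $(\alpha,a)\in Z\times V$ with $a\in\Sing(\alpha)$ has a component that dominates $Z$, with general fibre of dimension at least $m-k$. By generic smoothness, this component has a dense open subset $I$ that maps smoothly to the smooth locus of $Z$. Fix $\alpha$ in the image, and let $\Sigma\subset V$ be the fibre of $I$ above it. Then $\Sigma$ is smooth, of dimension at least $m-k$.

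The function $(\alpha,a)\mapsto\alpha(a^d)$ vanishes on $I$. Let $\beta\in T_\alpha Z\subset A_d^*$ and $a\in\Sigma$. We can lift $\beta$ to a tangent vector $(\beta,b)$ to $I$ at $(\alpha,a)$, and differentiation gives $\beta(a^d)+d\alpha(a^{d-1}b)=0$. The second term is zero, since $a\in\Sing(\alpha)$. Hence
\begin{equation}\label{eq:vanish}
\beta(a^d)=0\quad\text{for all $\beta\in T_\alpha Z$ and all $a\in\Sigma$.}
\end{equation}

Now fix $a\in\Sigma$ and let $W=T_a\Sigma$, which has codimension at most $k$ in $V$. Put
$$
T_j=\{\beta\in T_\alpha Z:\beta(a^{d-j}A_j)=0\}.
$$
The spaces $a^{d-j}A_j$ increase with $j$, so that $T_\alpha Z=T_0\supset T_1\supset\dots\supset T_d=0$.

Let $\beta\in T_{j-1}$ and $w\in W$. As $\Sigma$ is smooth, it contains a formal arc $a+tw(t)$ with $w(t)\in V[[t]]$ and $w(0)=w$. By \eqref{eq:vanish},
$$
\sum_{i=0}^d\binom dit^i\beta\big(a^{d-i}w(t)^i\big)=0.
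$$
The terms with $i<j$ vanish identically, because $\beta\in T_{j-1}$. The coefficient of $t^j$ therefore gives $\beta(a^{d-j}w^j)=0$. It follows that the functional $x\mapsto\beta(a^{d-j}x)$ on $A_j$ annihilates $W^j$. This functional is zero precisely when $\beta\in T_j$, and so $T_{j-1}/T_j$ embeds in $(A_j/W^j)^*$. We conclude that
\[
\dim Z\leq\sum_{j=1}^d\dim(A_j/W^j)\leq\sum_{j=1}^d\lambda_j(A)k.\qedhere
\]
\end{proof}

\subsection{Arbitrary characteristic}
Generic smoothness can fail in characteristic $p$. We use the same filtration, but count jets in the singular locus instead of differentiating with respect to $\alpha$. The resulting bound involves only twofold products.

\begin{proposition}\label{p:jets}
If $\lambda(A)\leq\lambda$, then $\dim U_k\leq\frac12d(d+1)\lambda^{d-1}k$.
\end{proposition}

\begin{proof}
It suffices to treat the locus $U$ on which $\rk(\alpha)$ equals $k$. Put
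$$
R=K[t_1,\dots,t_\lambda]/(t_1,\dots,t_\lambda)^d,\qquad\ell=\dim_KR\leq\sum_{i=0}^{d-1}\lambda^i,\qquad\kappa=\sum_{i=0}^{d-1}i\lambda^i.
$$
For $x\in V\otimes R$, write $x^{d-1}=\sum_{|\ba|<d}x_\ba t^\ba$ with $x_\ba\in A_{d-1}$, and let
$$
J(x)=\sum_\ba x_\ba V\subset A_d.
$$
Let $\Omega\subset V\otimes R$ be the open set on which $\codim J(x)\leq\kappa k$. Then
$$
I=\{(\alpha,x)\in U\times\Omega:\alpha(J(x))=0\}
$$
has dimension at most $\ell m+\kappa k$. We claim that each fibre of $I\to U$ has dimension at least $\ell(m-k)$. This gives
$$
\dim U\leq(\ell+\kappa)k\leq\sum_{i=0}^{d-1}(i+1)\lambda^ik,
$$
which proves the proposition.

To establish the claim, fix $\alpha\in U$ and let $\Sigma$ be the smooth locus of a component of $\Sing(\alpha)$ of dimension $m-k$. The $R$-valued points of $\Sigma$ form an iterated affine bundle over $\Sigma$. They make up an irreducible locally closed subset $\Sigma(R)\subset V\otimes R$ of dimension $\ell(m-k)$. Each $x\in\Sigma(R)$ satisfies the equations of $\Sing(\alpha)$ over $R$, which say that $\alpha(J(x))=0$. So we only need to find one point of $\Sigma(R)$ in $\Omega$.

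Choose $a\in\Sigma$, and let $w_1,\dots,w_\lambda\in T_a\Sigma$ and $\fw$ be given by Lemma \ref{l:gen}. By smoothness, there exists $x\in\Sigma(R)$ with
$$
x\equiv a+t_1w_1+\dots+t_\lambda w_\lambda\pmod{(t_1,\dots,t_\lambda)^2}.
$$
Expand $x^{d-1}$ in powers of $x-a$. For $|\ba|=i\geq1$, this gives
$$
x_\ba\equiv\frac{(d-1)!}{(d-1-i)!\,\ba!}\,a^{d-1-i}w^\ba\pmod{a^{d-i}A_{i-1}}.
$$
The numerical factor is non-zero in $K$. Put $E_i=a^{d-1-i}A_{i+1}$, so that $E_0\subset\dots\subset E_{d-1}=A_d$. We have $E_0\subset J(x)$, and the congruence shows that
$$
a^{d-1-i}\fw^iV\subset J(x)+E_{i-1}\qquad(1\leq i\leq d-1).
$$
Hence $(J(x)+E_i)/(J(x)+E_{i-1})$ is a quotient of $A_{i+1}/\fw^iV$, and has dimension at most $i\lambda^ik$. Summing over $i$, we find that $x\in\Omega$.
\end{proof}

\subsection{Cubic forms}
For a form $P$ on a vector space, let $c(P)$ be the codimension of the cone $\nabla P=0$. The next lemma combines two known arguments. The first compares the geometric and slice ranks of a trilinear form \cite{AKZ, CM}, and the second underlies the supermultiplicativity of Derksen's $G$-stable rank \cite{De}.

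\begin{lemma}\label{l:cubic}
Let $K$ have characteristic $0$ and let $f$ be a non-singular cubic form in $n$ variables. For any $\alpha\in A_3^*$, the form $\alpha\circ f$ on $V^{\oplus n}$ satisfies $c(\alpha\circ f)\geq\frac13n\rk(\alpha)$.
\end{lemma}

\begin{proof}
By the Lefschetz principle we may take $K=\CC$. Write $c=c(\alpha\circ f)$, and assume that $k=\rk(\alpha)\geq1$. Let $\Gamma_f$ and $\Gamma$ be the symmetric trilinear forms of $f$ and $\alpha\circ f$. Identifying $V^{\oplus n}$ with $V\otimes\CC^n$, we have
\begin{equation}\label{eq:kron}
\Gamma(a_1\otimes y_1,a_2\otimes y_2,a_3\otimes y_3)=\alpha(a_1a_2a_3)\Gamma_f(y_1,y_2,y_3).
\end{equation}

Let $g$ be a smooth point of a largest component of the cone $\Gamma(g,g,\cdot)=0$. The tangent space $T$ to this component at $g$ has codimension $c$. Each $v\in T$ extends to an arc $g+tv+t^2v'+\cdots$ in the cone. The coefficients of $t$ and $t^2$ give
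$$
\Gamma(g,v,\cdot)=0,\qquad\Gamma(v,v,\cdot)+2\Gamma(g,v',\cdot)=0.
$$
Evaluating the second identity at $v$, we get $\Gamma(v,v,v)=0$. Hence $\Gamma$ vanishes on $T\times T\times T$.

By Bertini's theorem, the restriction of $a\mapsto\alpha(a^3)$ to a general subspace $V'\subset V$ of dimension $k$ is non-singular. A non-singular cubic form has a closed orbit under the special linear group \cite[Prop.~4.2]{GIT}. By the Kempf--Ness theorem \cite{KN}, there is therefore a Hermitian inner product such that its symmetric coefficients $\gamma_{ijl}$, in any orthonormal basis, make the matrix
$$
\Big(\sum_{j,l}\gamma_{ijl}\overline{\gamma_{i'jl}}\Big)_{i,i'}
$$
a positive scalar. Choose such inner products on $V'$ and $\CC^n$. By \eqref{eq:kron}, the restriction of $\Gamma$ to $V'\otimes\CC^n$ has the same property, with scalar $\sigma>0$, say.

Take an orthonormal basis of $V'\otimes\CC^n$ of which at most $c$ members lie outside $T$. Every non-zero coefficient of $\Gamma$ involves one of these members. Thus $nk\sigma=\sum_{i,j,l}|\gamma_{ijl}|^2\leq3c\sigma$, as required.
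\end{proof}

\subsection{The circle method}
We need the following case of Katz's estimate \cite[Thm.~4]{Ka}; see also \cite[Thm.~7]{HL2}. If $P$ is a non-zero form of degree $d$ in $N$ variables over $\FF_q$, with $\gcd(d,q)=1$, and $\psi$ is a non-trivial additive character, then
\begin{equation}\label{eq:katz}
\sum_{x\in\FF_q^N}\psi(P(x))=O_{d,N}\big(q^{N-c(P)/2}\big).
\end{equation}

\begin{proposition}\label{p:circle}
Let $F=(F_1,\dots,F_h)$ be forms of degree $d$ in $N$ variables over $K$. Suppose that the cone $C_j=\{\alpha\in K^h:c(\alpha\cdot F)\leq j\}$ has dimension less than $j/2$, for each $j\geq1$. Then the affine variety $M$ given by $F=0$ is irreducible of dimension $N-h$.
\end{proposition}

\begin{proof}
The forms are defined over a finitely generated subring of $K$ that contains $1/d$. Over this ring, $M$ and $C_1,\dots,C_N$ spread out to closed sets whose fibres are defined in the same way. The dimension and the number of geometrically irreducible components of the fibres are constant on a dense open subset of the base \cite[Sects.~9.2 and 9.7]{EGA}. On choosing a closed point there, we may assume that $F$ is defined over a finite field of characteristic prime to $d$.

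Let $\FF_q$ run over the finite extensions of this field. We have $C_1=\{0\}$, so $\alpha\cdot F\neq0$ for $\alpha\neq0$. Orthogonality of characters and \eqref{eq:katz} give
\begin{align*}
\#M(\FF_q)&=q^{-h}\sum_{\alpha\in\FF_q^h}\sum_{x\in\FF_q^N}\psi(\alpha\cdot F(x))\\
&=q^{N-h}\Big(1+O\Big(\sum_{j=1}^Nq^{\dim C_j-j/2}\Big)\Big)=q^{N-h}\big(1+O(q^{-1/2})\big),
\end{align*}
where the implied constants do not depend on $q$. Every component of $M$ has dimension at least $N-h$. By the Lang--Weil estimate, there is exactly one component, and its dimension is $N-h$.
\end{proof}

\section{Proof of Theorem \ref{t:fermat}}\label{s:proof}

For either choice of the integer $\Lambda$, Propositions \ref{p:zero} and \ref{p:jets} give
\begin{equation}\label{eq:U}
\dim U_k\leq\Lambda k\quad\text{for all } k\geq0.
\end{equation}
We shall apply Proposition \ref{p:circle} to the $h(d)$ equations of $M(A,f)$, whose linear combinations are the forms $\alpha\circ f$ with $\alpha\in A_d^*$.

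Let $f=x_1^d+\dots+x_n^d$, with $n>2\Lambda$. The gradient of $\alpha\circ f$ vanishes at $\g$ exactly when every $g_i$ lies in $\Sing(\alpha)$. Hence $c(\alpha\circ f)=n\rk(\alpha)$, and
$$
\dim C_j=\dim U_{\lfloor j/n\rfloor}\leq\frac{\Lambda j}{n}<\frac j2
$$
for $j\geq1$. Therefore $M(A,f)$ is irreducible of dimension $nm-h(d)$. It is a complete intersection, and so it is reduced provided that it has one smooth point.

To find such a point, consider the tuples $(a_1,\dots,a_\Lambda)\in V^{\oplus\Lambda}$ with $\sum_ia_i^{d-1}V\neq A_d$. For each of them there exists $[\alpha]\in\PP(A_d^*)$ with $a_1,\dots,a_\Lambda\in\Sing(\alpha)$. By \eqref{eq:U}, they form a set of dimension at most
$$
\max_{k\geq1}\big(\Lambda k-1+\Lambda(m-k)\big)<\Lambda m.
$$
Choose a tuple outside this set, and let $\zeta\in K$ satisfy $\zeta^d=-1$. Then
$$
\g=(a_1,\dots,a_\Lambda,\zeta a_1,\dots,\zeta a_\Lambda,0,\dots,0)
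$$
lies on $M(A,f)$ and satisfies \eqref{eq:smooth}. This proves that the Fermat form is good.

Finally, let $K$ have characteristic $0$ and let $f$ be a non-singular cubic form. By Lemma \ref{l:cubic} and \eqref{eq:U}, we have $\dim C_j\leq3\Lambda j/n$. Hence $M(A,f)$ is irreducible of dimension $nm-h(3)$ as soon as $n>6\Lambda$.

To see that it is reduced when $n>12\Lambda$, we apply this conclusion to the algebra $A'$ with $A'_j=A_j\oplus\varepsilon A_j$ for $j\geq1$, where $\varepsilon^2=0$. Given $W\subset A_1'$, let $W_0\subset V$ be its image modulo $\varepsilon$, and let $W_1=\{w\in V:\varepsilon w\in W\}$. Then $\codim W=\codim W_0+\codim W_1$. The space $W^j$ maps onto $W_0^j$ and contains $\varepsilon(W_0\cap W_1)^j$, whence $\lambda_j(A')\leq2\lambda_j(A)$. It follows that $M(A',f)$ has dimension $2(nm-h(3))$. But its points are the pairs consisting of a point of $M(A,f)$ and a tangent vector at that point. So the tangent space to $M(A,f)$ at a general point has dimension $nm-h(3)$. Thus $M(A,f)$ has a smooth point, and $f$ is good. This completes the proof of Theorem \ref{t:fermat}. \qed

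\begin{remark}\label{r:final}
The only loss that is not linear in $\Lambda$ comes from the use of Lemma \ref{l:starr}. The argument for cubics would give a linear bound for every smooth hypersurface of degree $d$ if one knew that $c(\alpha\circ f)\geq\delta_d\,n\rk(\alpha)$ for all non-singular $f$, with some $\delta_d>0$ depending only on $d$. We have not been able to prove this inequality for $d\geq4$.
\end{remark}

\end{document}
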